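# Treeability is $\boldsymbol\Sigma^1_2$-complete

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a countable Borel equivalence relation that is treeable modulo a null set for every Borel probability measure, but is not Borel treeable. We deduce in ZFC that treeability is $\boldsymbol\Sigma^1_2$-complete and that it is not effective. We also prove that a countable Borel equivalence relation is measure-hyperfinite if and only if it is Fréchet amenable.

## 1. Introduction

A countable Borel equivalence relation (CBER) is *hyperfinite* if it is an increasing union of Borel equivalence relations with finite classes. It is *treeable* if its classes are the components of an acyclic Borel graph, called a *treeing*. It is *measure-hyperfinite*, or *measure-treeable*, if for every Borel probability measure it has the corresponding property on a conull Borel set. See [JKL, Kec] for background.

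Three basic questions arise for both hyperfiniteness and treeability.

1. Does the measure-theoretic property imply the Borel one?
2. Is the Borel property simpler than its obvious $\boldsymbol\Sigma^1_2$ definition?
3. If a $\Delta^1_1$ relation has the property, does it have a $\Delta^1_1$ witness?

### Previous results

For hyperfiniteness all three questions are open. Frisch, Shinko and Vidnyánszky [FSV] proved that hyperfiniteness is $\boldsymbol\Sigma^1_2$-complete *if* some increasing union of hyperfinite relations is not hyperfinite. Under $\boldsymbol\Sigma^1_2$-determinacy, they drew the same conclusion from a uniform negative answer to Question 3.

For treeability, to our knowledge, all three questions were also open. The known proofs that a CBER is not treeable exhibit a measure for which it is not treeable almost everywhere; see [Gab, JKL, Kec] and the recent [TT]. Baire category cannot give such a proof, since every CBER is hyperfinite on a comeager set.

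Several neighbouring results are known.

- Marks's determinacy method [Mar] gives non-measure-theoretic obstructions to colouring Borel graphs, even hyperfinite ones [CJMST, BCGGRV].
- Borel 3-colourability is $\boldsymbol\Sigma^1_2$-complete [TV], as is Borel reducibility between pairs of CBERs [AK].
- Bursics, Imolay-Kocsis, Lyons and Vidnyánszky [BILV] found Ramsey-theoretic obstructions to hypersmoothness through Borel cohomology. Their examples have uncountable classes, and they leave the countable case open.

### New results

We answer all three questions for treeability, unconditionally.

**Theorem A.** *There is a free Borel action of a finitely presented group whose orbit equivalence relation is measure-treeable but not treeable.*

**Theorem B.** *The set of Borel codes of treeable CBERs is $\boldsymbol\Sigma^1_2$-complete. Moreover, there is a treeable $\Delta^1_1$ CBER with no $\Delta^1_1$ treeing.*

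This rules out a Glimm–Effros type dichotomy for treeability. There is no countable, or even $\boldsymbol\Sigma^1_2$, family of non-treeable CBERs such that every non-treeable CBER lies above one of them under Borel reducibility. Such a family would make non-treeability $\boldsymbol\Sigma^1_2$.

Our third theorem concerns measure-hyperfiniteness. Jackson, Kechris and Louveau [JKL] introduced a purely Borel transfinite hierarchy of amenability notions, whose union is called *Fréchet amenability* (see Section 6). Their work gives

$$\text{hyperfinite}\ \Rightarrow\ \text{1-amenable}\ \Rightarrow\ \text{Fréchet amenable}\ \Rightarrow\ \text{measure-hyperfinite}.$$

To our knowledge none of the converses was known. We prove the last one.

**Theorem C.** *A CBER is measure-hyperfinite if and only if it is Fréchet amenable.*

We do not settle Questions 1–3 for hyperfiniteness, or the increasing union problem. The proof of Theorem A makes essential use of nonamenable measure-preserving subrelations.

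### Method

Let $\Gamma$ be the free product of 81 groups of order two. To each free Borel $\Gamma$-space $Y$ we attach a CBER $E_Y$ that fibres over $Y$, with a probability space in each fibre.

An arbitrary treeing of $E_Y$ may have edges of unbounded length. Nevertheless, taking von Neumann traces in the fibres turns it into a solution of a local colouring problem on $Y$ (Section 3). The determinacy method supplies a hyperfinite $Y$ on which this problem has no Borel solution. Hyperfiniteness of $Y$, on the other hand, lets us build treeings over very large subsets of $Y$ (Sections 2 and 4).

The use of $\ell^2$-dimension follows Gaboriau [Gab]. The new point is to record where in $Y$ the dimension is located.

## 2. The relations $E_Y$

Let $I=\{1,\dots,9\}^2$. We regard $\iota=(i,j)\in I$ as the edge $\{a_i,b_j\}$ of the complete bipartite graph $K_{9,9}$. Put
$$\Gamma=\langle t_\iota\ (\iota\in I)\mid t_\iota^2=1\rangle .$$
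Let $S$ be the set of 36 *letters* $a_{i,\ell},b_{j,\ell}$, where $1\le i,j\le 9$ and $\ell\in\{1,2\}$. For $\iota=(i,j)$ put
$$w_{\iota,\ell}=a_{i,\ell}\,b_{j,\ell},\qquad W_\iota=\{w_{\iota,1},w_{\iota,2}\}.$$
Define
$$G=\big\langle\, S,\ t_\iota\ (\iota\in I)\ \big|\ t_\iota^2=1,\ \ t_\iota w_{\iota,\ell}=w_{\iota,\ell}t_\iota\ \ (\iota\in I,\ \ell=1,2)\,\big\rangle .$$
Killing the letters gives a homomorphism $\pi:G\to\Gamma$. Let $\Omega$ be the free part of the shift action of $G$ on $2^G$, with its invariant Bernoulli probability measure $\mu$.

For a free Borel $\Gamma$-space $Y$, let $E_Y$ be the orbit relation of the free action
$$g(y,\omega)=(\pi(g)y,\ g\omega)$$
of $G$ on $Y\times\Omega$. We say that $(y,\omega)$ lies *over* $y$.

We view $Y$ as an 81-regular forest, with an edge labelled $\iota$ between $y$ and $t_\iota y$. A *good orientation* of $Y$ is a Borel orientation of this forest with all out-degrees at most 3 and no infinite directed path $y_0\to y_1\to\cdots$.

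**Proposition 2.1.** *If $Y$ has a good orientation, then $E_Y$ is treeable. The treeing can be chosen so that the pairs $\{x,cx\}$, for $c\in S$ and $x$ over a vertex of out-degree zero, are pairwise distinct edges of it.*

*Proof.* On each $E_Y$-class consider the following 2-complex. It has a *letter edge* from $x$ to $cx$ for each $x$ and each $c\in S$, and one edge for each unordered pair $\{x,t_\iota x\}$. For each such pair and each $\ell$, it has one hexagon with boundary
$$x,\quad b_{j,\ell}x,\quad w_{\iota,\ell}x,\quad t_\iota w_{\iota,\ell}x=w_{\iota,\ell}t_\iota x,\quad b_{j,\ell}t_\iota x,\quad t_\iota x,$$
where $\iota=(i,j)$. This is the Cayley complex of $G$ with the bigons for $t_\iota^2$ collapsed and duplicate cells removed. It is therefore connected and simply connected.

Fix $y\in Y$. The labels of the edges leaving $y$ form a set of at most three edges of $K_{9,9}$, hence a forest. By repeatedly removing a leaf, we can list them as $\iota_1,\dots,\iota_d$ and choose endpoints $c_m\in\iota_m$ so that
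$$c_m\notin\iota_{m'}\quad\text{whenever } m'<m. \tag{2.1}$$
Make these choices by a fixed rule depending only on the set of labels. For each $m$ and $\ell$, delete all edges over $y$ labelled by the letter $(c_m)_\ell$. Do this for every $y$. The remaining graph is Borel, and we show that it is a tree on each class.

Each hexagon lies over an oriented edge $y\to y'$, whose label is some $\iota_m$ in the list for $y$. It contains exactly one edge over $y$ labelled $(c_m)_\ell$, where $\ell$ is the index of the hexagon. Match the hexagon with that edge. This is a bijection between hexagons and deleted edges.

Let $h(y)$ be the maximal length of a directed path starting at $y$. It is finite by König's lemma. Give the matched pair above the rank $3h(y)+m$. Every other deleted edge of the hexagon has smaller rank. For an edge over $y$ this follows from (2.1), and for an edge over $y'$ it follows from $h(y')<h(y)$.

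Thus the whole complex is obtained from the remaining graph by elementary expansions, adding the matched pairs in order of rank. Expansions and increasing unions of them preserve $\pi_0$ and $\pi_1$. So the remaining graph is connected and simply connected on each class. No edge was deleted over a vertex of out-degree zero. ∎

## 3. From a treeing to a local colouring

An *independent cover* of $Y$ is a family of Borel sets $(A_\iota)_{\iota\in I}$ with
$$Y=\bigcup_{\iota\in I} A_\iota,\qquad A_\iota\cap t_\iota A_\iota=\emptyset\quad(\iota\in I).$$

**Proposition 3.1.** *If $E_Y$ is treeable, then $Y$ has an independent cover.*

Fix a Borel treeing $T$ of $E_Y$. Orient its edges using a Borel linear order, and write $o(e)$ for the origin of $e$. For a class $C$, let $T_C$ be the set of edges in $C$, and let $C_y$ be the set of points of $C$ over $y$.

For $x,x'\in C$, let $[x,x']\in\ell^2(T_C)$ be the signed indicator function of the $T$-path from $x$ to $x'$. Since $T$ is acyclic,
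$$[x,x']+[x',x'']=[x,x'']. \tag{3.1}$$

For $y\in Y$ and finite $Q\subseteq G$, define
$$V_C(y,Q)=\overline{\operatorname{span}}\,\{[x,gx]:x\in C_y,\ g\in Q\}\subseteq\ell^2(T_C).$$
Let $P_{y,Q}$ denote the orthogonal projection onto this space, in whichever class is under consideration. Define a measure on the countable set $\Gamma y$ by
$$\tau_{y,Q}(Z)=\sum_{z\in Z}\int_\Omega\ \sum_{e:\,o(e)=(z,\omega)}\|P_{y,Q}\delta_e\|^2\,d\mu(\omega).$$

We will use two immediate properties.

- *Borelness.* For each $\gamma\in\Gamma$, the function $y\mapsto\tau_{y,Q}(\{\gamma y\})$ is Borel. Indeed, the spanning vectors can be enumerated using $G$, and Gram–Schmidt shows that the integrand is Borel.
- *Monotonicity.* If $y'\in\Gamma y$ and $V_C(y,Q)\subseteq V_C(y',Q')$ for every $C$, then $\tau_{y,Q}\le\tau_{y',Q'}$ as measures.

**Lemma 3.2.** *For every $y\in Y$:*

(a) *$\tau_{y,Q}(\Gamma y)\le|Q|$ for every finite $Q\subseteq G$;*

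(b) *$\tau_{y,W_\iota}(\Gamma y)=2$ for every $\iota\in I$.*

*Proof.* Work on $X_0=\Gamma y\times\Omega$, with the product $\lambda$ of counting measure and $\mu$. The group $G$ acts freely and preserves $\lambda$. Hence every nonnegative Borel function $f$ on $E_Y{\restriction}X_0$ satisfies the mass transport identity
$$\int\sum_{x'\in Gx}f(x,x')\,d\lambda(x)=\int\sum_{x'\in Gx}f(x',x)\,d\lambda(x). \tag{3.2}$$

(a) Let $D=(\{y\}\times\Omega)\times Q$. Equip it with the product $\rho$ of $\mu$ and counting measure, so that $\rho(D)=|Q|$. Let $G_k$ be the ball of radius $k$ in $G$. Choose increasing Borel sets $D_k$ with union $D$ such that

$$(x,g)\in D_k\ \Longrightarrow\ \text{the $T$-path from $x$ to $gx$ lies in }G_kx. \tag{3.3}$$

For each class $C\subseteq X_0$, consider the operator
$$M_k:\ell^2\big(D_k\cap(C\times Q)\big)\to\ell^2(T_C),\qquad M_k\delta_{(x,g)}=[x,gx].$$
Its matrix entries lie in $\{0,\pm1\}$. By (3.3), each row and each column has at most $|G_k||Q|$ nonzero entries. So $M_k$ is bounded.

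Let $J_k$ be the partial isometry in the polar decomposition of $M_k$. It is the strong limit of $M_k(M_k^*M_k+\varepsilon)^{-1/2}$ as $\varepsilon\to0$, so its matrix entries are Borel. Let $P_k=J_kJ_k^*$ be the projection onto the closure of the range of $M_k$.

For each $(x,g)\in D_k$ and each edge $e$ in the class of $x$, send mass $|\langle J_k\delta_{(x,g)},\delta_e\rangle|^2$ from $x$ to $o(e)$. Then (3.2) gives
$$\int\sum_{e:\,o(e)=x}\|P_k\delta_e\|^2\,d\lambda(x)=\int_{D_k}\|J_k\delta_d\|^2\,d\rho(d)\le\rho(D_k), \tag{3.4}$$
with equality if $M_k$ is injective on every class. The projections $P_k$ increase strongly to $P_{y,Q}$. By monotone convergence, the left side of (3.4) tends to $\tau_{y,Q}(\Gamma y)$. This proves (a).

(b) Let $Q=W_\iota$, with $\iota=(i,j)$. It suffices to choose the sets $D_k$ so that every $M_k$ is injective.

Orient the single orbit $\Gamma y$ towards $y$. This is a good orientation of $\Gamma y$. By Proposition 2.1, there is a Borel treeing $T'$ of $E_Y{\restriction}X_0$ containing all letter edges over $y$.

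For equivalent $x,x'\in X_0$, define a finitely supported function $\theta(x,x')$ on $D$ as follows. Its value at $(u,w_{\iota,\ell})$ is the signed number of times the $T'$-path from $x$ to $x'$ crosses the edge from $u$ to $b_{j,\ell}u$. Then $\theta$ is additive, as in (3.1).

For $x$ over $y$, the $T'$-path from $x$ to $w_{\iota,\ell}x$ is $x,\ b_{j,\ell}x,\ a_{i,\ell}b_{j,\ell}x$. Hence $\theta(x,gx)=\delta_{(x,g)}$ for all $(x,g)\in D$.

For an edge $e$ of $T$ from $u$ to $u'$, put $\Theta\delta_e=\theta(u,u')$, and extend linearly. Additivity gives
$$\Theta[x,gx]=\delta_{(x,g)}\qquad\text{for }(x,g)\in D. \tag{3.5}$$

Let $T_k$ be the set of edges $e$ of $T$ in $X_0$ such that the $T'$-path between the endpoints of $e$ lies in $G_k\,o(e)$. The restriction of $\Theta$ to $\ell^2(T_k\cap T_C)$ is bounded: its entries lie in $\{0,\pm1\}$, with at most $|G_k|^2$ nonzero entries in each row and column.

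Now let $D_k$ consist of those $(x,g)$ whose $T$-path lies in $G_kx$ and uses only edges of $T_k$. These sets increase to $D$ and satisfy (3.3). By (3.5), $M_k$ has a bounded left inverse, so it is injective. ∎

*Proof of Proposition 3.1.* Remove the edge $\{y,t_\iota y\}$ from the tree $\Gamma y$, and let $Z_\iota(y)$ be the half containing $t_\iota y$. Define Borel functions
$$\varphi_\iota(y)=\tau_{y,W_\iota}\big(Z_\iota(y)\big).$$

*An inequality at each vertex.* The letters preserve each fibre, so (3.1) gives $V_C(y,W_\iota)\subseteq V_C(y,S)$. For fixed $y$, the sets $Z_\iota(y)$ are pairwise disjoint. By monotonicity and Lemma 3.2(a),
$$\sum_{\iota\in I}\varphi_\iota(y)\le\sum_{\iota\in I}\tau_{y,S}\big(Z_\iota(y)\big)\le|S|=36. \tag{3.6}$$

*An inequality at each edge.* Write $t=t_\iota$, $y'=ty$ and $Q=W_\iota\cup\{t\}$. For $x\in C_y$ and $w\in W_\iota$, the relation $tw=wt$ gives
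$$[tx,wtx]=-[x,tx]+[x,wx]+[wx,twx].$$
Also $[tx,x]=-[x,tx]$. Thus $V_C(y',Q)\subseteq V_C(y,Q)$, and by symmetry the two spaces are equal.

Let $\sigma=\tau_{y,Q}=\tau_{y',Q}$. This measure has total mass at most 3, and it dominates both $\tau_{y,W_\iota}$ and $\tau_{y',W_\iota}$. The sets $Z_\iota(y)$ and $Z_\iota(y')$ partition $\Gamma y$, so Lemma 3.2(b) gives
$$2\le\varphi_\iota(y)+\sigma\big(Z_\iota(y')\big),\qquad 2\le\varphi_\iota(y')+\sigma\big(Z_\iota(y)\big).$$
Adding these, we obtain
$$\varphi_\iota(y)+\varphi_\iota(t_\iota y)\ge1. \tag{3.7}$$

Put $A_\iota=\{y:\varphi_\iota(y)<1/2\}$. These sets cover $Y$ by (3.6), because $81/2>36$. By (3.7), $A_\iota\cap t_\iota A_\iota=\emptyset$. ∎

## 4. The base space

### 4.1. A hyperfinite action with no independent cover

The next proposition is not new. It is the hyperfinite form of Marks's theorem [Mar, CJMST]. We include a proof, following the homomorphism graph method of [BCGGRV].

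We use Borel determinacy and the following standard fact. For a Borel family of games on $\mathbb N$, indexed by a Polish space, the set of parameters for which a given player wins has the Baire property [Kec78]. (Such sets are provably $\boldsymbol\Delta^1_2$, so this also follows from [FN].)

**Proposition 4.1.** *There is a free Borel $\Gamma$-space $Y$ with no independent cover whose orbit relation is an increasing union of Borel equivalence relations $F_k$ with classes of size at most $2^k$.*

*Proof.* Computably choose strings $s_n\in2^n$ and labels $\iota(n)\in I$ so that, for every $\iota$, each binary string is extended by some $s_n$ with $\iota(n)=\iota$. Let $H_\iota$ be the graph on $2^{\mathbb N}$ with edges
$$\{s_n0z,\ s_n1z\}\qquad(\iota(n)=\iota,\ z\in2^{\mathbb N}).$$
These graphs are edge-disjoint. Their union is the acyclic graph $\mathbb G_0$ of [KST].

Every $H_\iota$-independent set with the Baire property is meager. Otherwise it would be comeager in the cylinder of some $s_n$ with $\iota(n)=\iota$, and flipping coordinate $n$ would produce an edge inside it.

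Let $Y$ be the set of maps $y:\Gamma\to2^{\mathbb N}$ such that $y(\gamma)$ and $y(\gamma t_\iota)$ are $H_\iota$-adjacent for all $\gamma$ and $\iota$. Let $\Gamma$ act by $(\delta y)(\gamma)=y(\delta^{-1}\gamma)$.

Each $y\in Y$ sends paths in the Cayley tree of $\Gamma$ to non-backtracking walks in $\mathbb G_0$, so $y$ is injective. Consequently the action is free, and $y\mapsto y(1)$ is injective on each orbit. Put $y\,F_k\,y'$ if $y$ and $y'$ are in the same orbit and $y(1),y'(1)$ agree outside the first $k$ coordinates. These relations are as required.

Suppose that $A_\iota\subseteq Y$ are Borel sets with $A_\iota\cap t_\iota A_\iota=\emptyset$. We find a point outside all of them. Let $O$ be the comeager set of $h\in2^{\mathbb N}$ such that every finite modification of $h$ has an $H_\iota$-neighbour for every $\iota$.

For $H_\iota$-adjacent $h,h'\in O$, define a game $\mathcal G_\iota(h,h')$ that builds $y\in Y$ with $y(1)=h$ and $y(t_\iota)=h'$. Cut the Cayley tree at the edge $\{1,t_\iota\}$. In round $n\ge1$:

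- Player I labels the vertices on the side of $1$ at distance $n$ from $1$.
- Player II then labels the vertices on the side of $t_\iota$ at distance $n$ from $t_\iota$.

Both must respect the adjacency conditions defining $Y$. The set of legal moves is always countable and nonempty. Player II wins if $y\notin A_\iota$.

Player I cannot win both $\mathcal G_\iota(h,h')$ and $\mathcal G_\iota(h',h)$. Playing the two strategies against each other would give $y$ with $y,t_\iota y\in A_\iota$. By determinacy, the set
$$\{h\in O:\text{ II wins }\mathcal G_\iota(h,h')\text{ for no $H_\iota$-neighbour $h'$ of }h\}$$
is therefore $H_\iota$-independent. It has the Baire property, so it is meager. Hence we can choose $h\in O$, neighbours $h_\iota$, and winning strategies for II in all the games $\mathcal G_\iota(h,h_\iota)$.

Set $y(1)=h$ and $y(t_\iota)=h_\iota$. Suppose $y$ is defined on the ball of radius $n$. This specifies Player I's $n$th move in every game. Use II's response in game $\iota$ to label the reduced words of length $n+1$ beginning with $t_\iota$. The resulting $y\in Y$ follows all these strategies, so it lies in no $A_\iota$. ∎

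### 4.2. Good orientations on large subsets

From now on, fix this $Y$ and these relations $F_k$. The next construction is a variant of the usual "toast" constructions of nested finite sets.

**Proposition 4.2.** *There is a Borel set $U\subseteq\mathbb N^{\mathbb N}\times Y$ with $\Gamma$-invariant sections $U_p$ such that:*

(i) *$U$ has a good orientation, where $\Gamma$ acts on the second coordinate;*

(ii) *for each $y$, the set $\{p:y\notin U_p\}$ is $K_\sigma$;*

(iii) *each Borel probability measure on $Y$ concentrates on some $U_p$.*

*Proof.* Write $N_r(A)$ for the closed $r$-neighbourhood of $A$ in the forest $Y$. Let $k(y,r)$ be the least $k$ with $N_r(\{y\})\subseteq[y]_{F_k}$. For $p\in\mathbb N^{\mathbb N}$, define
$$R_0=0,\qquad r_n=4R_n+5,\qquad R_{n+1}=2^{p(n)}r_n,$$
$$B_n=\{y:k(y,r_n)\le p(n)\},\qquad U_p=\Big\{y:\Gamma y\subseteq\bigcup_nB_n\Big\}.$$
Note that $r_n$ depends only on $p{\restriction}n$.

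*Proof of (ii).* A point $z$ lies outside $\bigcup_nB_n$ exactly when $p$ is a branch of the finitely branching tree
$$\mathcal T_z=\{s\in\mathbb N^{<\mathbb N}:\ s(n)<k(z,r_n(s{\restriction}n))\text{ for all }n<|s|\}.$$
Therefore
$$\{p:y\notin U_p\}=\bigcup_{z\in\Gamma y}[\mathcal T_z], \tag{4.1}$$
which is $K_\sigma$.

*Proof of (iii).* Given $\nu$, let $\nu'$ be a convex combination of all its $\Gamma$-translates, with positive weights. Choose $p(n)$ recursively so that $\nu'(B_n)\ge1-2^{-n}$. Then $\bigcup_nB_n$ is $\nu'$-conull, and so $\nu(U_p)=1$.

*Proof of (i).* Fix $p$. All the following constructions are Borel uniformly in $p$.

**Step 1: an exhaustion with finite components.** Let $L_0=\emptyset$. Let $L_{n+1}$ be the union of $L_n$, $B_n$, and all components of $N_1(L_n)$ that meet $B_n$.

We show by induction that the components of $N_1(L_n)$ have diameter at most $R_n$. Assume this for $n$. Then
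$$N_1(L_{n+1})\subseteq N_1(L_n)\cup N_{R_n+1}(B_n).$$
Let $M$ be a component of $N_1(L_{n+1})$. If $M\subseteq N_1(L_n)$, we are done. Otherwise each $u\in M$ is within distance $R_n+1$ of $M\setminus N_1(L_n)$. Hence it is within distance $2R_n+2$ of some point $\beta(u)\in B_n$.

For adjacent $u,u'\in M$, the points $\beta(u),\beta(u')$ are at distance at most $r_n$, so they are $F_{p(n)}$-equivalent. Thus $\beta(M)$ has at most $2^{p(n)}$ points and is connected by steps of length at most $r_n$. It follows that
$$\operatorname{diam}M\le(2^{p(n)}-1)r_n+4R_n+4\le R_{n+1}.$$

**Step 2: pieces.** Work inside $U_p$. Call a component of any $L_n$ a *piece*. Pieces are finite subtrees, and two pieces that meet or are adjacent are nested. Every finite subset of an orbit lies in a piece. So the pieces containing a given piece $K$ form an infinite chain, in which $K$ has an immediate successor $K^+$. We claim that
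$$N_1(K)\subseteq K^+. \tag{4.2}$$

Let $n$ be the last index for which $K$ is a component of $L_n$. Some neighbour $u$ of $K$ lies in $L_{n+1}\setminus L_n$. By the definition of $L_{n+1}$, the component of $N_1(L_n)$ containing $u$ meets $B_n$, and so is contained in $L_{n+1}$. This component contains $N_1(K)$, which proves (4.2).

A *boundary edge* of $K$ is an edge with exactly one endpoint in $K$. By (4.2), the smallest piece containing such an edge is $K^+$. Since disjoint pieces are not adjacent, (4.2) also shows that an edge is a boundary edge of at most one piece.

**Step 3: the orientation.** Root each piece at its least point in a Borel linear order. Orient each edge towards the root of the smallest piece containing it.

If $K$ is the smallest piece containing $y$, then each edge at $y$ is oriented using either $K$ or $K^+$. So all out-degrees are at most 2. Since $K$ is a subtree of $K^+$, at most one boundary edge of any piece $K$ points out of $K$. Call it the *exit* of $K$.

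Say that a piece has *type $\iota$* if it has no exit or its exit is labelled $\iota$. For each $y$, take the lexicographically least $\iota$ such that infinitely many pieces containing $y$ have type $\iota$. The chains of pieces containing two points of the same orbit eventually agree, so $\iota$ depends only on the orbit. In that orbit, reverse every exit labelled $\iota$.

Each vertex meets just one edge labelled $\iota$, so out-degrees are now at most 3. No edge now leaves a piece of type $\iota$. Indeed, its exit, if any, has been reversed, and its other boundary edges are not exits of any piece and so are unchanged. Every point lies in such a finite piece. Hence there is no infinite directed path. ∎

## 5. Proofs of Theorems A and B

Put $E=E_Y$ and $X=Y\times\Omega$.

*Proof of Theorem A.* By Propositions 3.1 and 4.1, $E$ is not treeable.

Given a Borel probability measure on $X$, apply Proposition 4.2(iii) to its projection to $Y$. Then some $U_p\times\Omega$ is conull. The restriction of $E$ to this set is $E_{U_p}$, which is treeable by Propositions 4.2(i) and 2.1. ∎

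For Theorem B we use the following special case of [FSV, Theorem 3.1], which rests on [TV, Theorem 1.6].

> Let $E$ and $F$ be Borel equivalence relations on standard Borel spaces $X$ and $Z$. Call a Borel set $V\subseteq\mathbb N^{\mathbb N}\times X$ *$F$-reducible* if there is a Borel map $f:V\to Z$ such that $f(p,\cdot)$ reduces $E{\restriction}V_p$ to $F$ for every $p$. Suppose that $E$ is not Borel reducible to $F$, and that there is an $F$-reducible set $V^0$ such that $\{p:(p,x)\notin V^0\}$ is $K_\sigma$ for every $x$. Then the set of Borel codes of $F$-reducible sets is $\boldsymbol\Sigma^1_2$-hard.

*Proof of Theorem B.* Treeability is $\boldsymbol\Sigma^1_2$, since being a code of a treeing of a coded CBER is a $\boldsymbol\Pi^1_1$ condition.

Let $F$ be the universal treeable CBER. A CBER is treeable exactly when it is Borel reducible to $F$ [JKL, Section 3]. The product of $F$ with equality on $\mathbb N^{\mathbb N}$ is treeable. Hence $V$ is $F$-reducible exactly when $({=}\times E){\restriction}V$ is treeable.

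The hypotheses of the quoted theorem hold with $V^0=U\times\Omega$, by Theorem A and Propositions 2.1 and 4.2. Extend $({=}\times E){\restriction}V$ to all of $\mathbb N^{\mathbb N}\times X$ by equality. This operation is Borel in the codes and does not affect treeability. So treeability is $\boldsymbol\Sigma^1_2$-hard.

For the effective statement, note that $Y$, $\Omega$, the actions and the function $k(y,r)$ are all $\Delta^1_1$. For a computable tree $\mathcal S\subseteq\mathbb N^{<\mathbb N}$, put
$$Y_{\mathcal S}=\{y\in Y:\ y\in U_p\text{ for every }p\in[\mathcal S]\}.$$
By (4.1) and König's lemma, $y\in Y_{\mathcal S}$ exactly when $\mathcal S\cap\mathcal T_z$ is finite for every $z\in\Gamma y$. Thus $Y_{\mathcal S}$ is invariant and is $\Delta^1_1$ uniformly in $\mathcal S$.

If $\mathcal S$ is well-founded, then $Y_{\mathcal S}=Y$. Otherwise $Y_{\mathcal S}$ is contained in some $U_p$. Hence
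$$E_{Y_{\mathcal S}}\text{ is treeable}\iff\mathcal S\text{ is ill-founded}.$$

The set of indices of trees $\mathcal S$ for which $E_{Y_{\mathcal S}}$ has a $\Delta^1_1$ treeing is $\Pi^1_1$, by restricted quantification [Mos, 4D.3]. The set of indices of ill-founded trees is not $\Pi^1_1$. So some treeable $E_{Y_{\mathcal S}}$ has no $\Delta^1_1$ treeing. ∎

**Remark.** Under the continuum hypothesis, $E$ even has a universally measurable treeing. Enumerate $\mathbb N^{\mathbb N}$ as $(p_\xi)_{\xi<\omega_1}$, and use the treeing associated with $p_\xi$ over $U_{p_\xi}\setminus\bigcup_{\eta<\xi}U_{p_\eta}$. By Proposition 4.2(iii), every measure concentrates on countably many of these Borel sets.

## 6. Measure-hyperfiniteness is Fréchet amenability

We recall the definitions from [JKL]. Let $\mathrm{Fr}_1$ be the cofinite filter on $\mathbb N$. For each countable $\alpha>1$, fix a nondecreasing sequence of ordinals $1\le\alpha_m<\alpha$. It is constantly $\beta$ if $\alpha=\beta+1$, and it is cofinal in $\alpha$ if $\alpha$ is a limit. Identifying $\mathbb N$ with $\mathbb N^2$, put
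$$A\in\mathrm{Fr}_\alpha\iff\{j:(m,j)\in A\}\in\mathrm{Fr}_{\alpha_m}\text{ for all but finitely many }m.$$

Now let $E$ be any CBER, on a standard Borel space $X$. An *assignment* $\lambda$ gives each $x\in X$ a probability measure $\lambda_x$ on $[x]_E$, with $(x,x')\mapsto\lambda_x(\{x'\})$ Borel. The relation $E$ is *$\alpha$-amenable* if there are assignments $(\lambda^j)_{j\in\mathbb N}$ such that
$$\lim_{j\to\mathrm{Fr}_\alpha}\|\lambda^j_x-\lambda^j_{x'}\|_1=0\qquad\text{whenever }x\,E\,x'.$$
It is *Fréchet amenable* if it is $\alpha$-amenable for some countable $\alpha$.

*Proof of Theorem C.* By the Feldman–Moore theorem, $E$ is induced by a Borel action of a countable group $\Lambda$.

One direction is known [JKL], and we recall the reason. By induction on $\alpha$, the reverse Fatou inequality holds along $\mathrm{Fr}_\alpha$ for uniformly bounded Borel functions. So, for any quasi-invariant probability measure, an $\alpha$-amenable relation has assignments that are asymptotically invariant in $L^1$. It is then hyperfinite almost everywhere by [CFW]. Every probability measure is absolutely continuous with respect to a quasi-invariant one.

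Conversely, suppose that $E$ is measure-hyperfinite. By a change of topology, assume that $X$ is a closed subset of $\mathbb N^{\mathbb N}$, that $\Lambda$ acts by homeomorphisms, and that each set $\{x:gx=x\}$ is clopen. Fix a finite set $Q\subseteq\Lambda$ and $\varepsilon>0$. For an assignment $\lambda$, put
$$e_\lambda(x)=\sum_{h\in Q}\|\lambda_x-\lambda_{hx}\|_1 .$$

Let $\mathcal C$ be the set of assignments of the form $\lambda_x=\sum_g c_x(g)\delta_{gx}$, where $c$ is a locally constant map from $X$ to the finitely supported probability measures on $\Lambda$. The set $\mathcal C$ is convex, and $e_\lambda$ is convex in $\lambda$. For $\lambda\in\mathcal C$, the function $e_\lambda$ is continuous.

**Step 1.** *For every Borel probability measure $\nu$, there is $\lambda\in\mathcal C$ with $\int e_\lambda\,d\nu<\varepsilon$.*

The relation $E$ is hyperfinite modulo $\nu'=\nu+\sum_{h\in Q}h_*\nu$. Take a selector for a sufficiently large finite subrelation. This gives a Borel map $g:X\to\Lambda$ such that
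$$g(x)\,x=g(hx)\,hx\quad\text{for all }h\in Q,$$
outside a set of arbitrarily small $\nu$-measure. By regularity and zero-dimensionality, $g$ agrees with a locally constant map $g'$ outside a set of arbitrarily small $\nu'$-measure. Take $\lambda_x=\delta_{g'(x)x}$.

**Step 2.** *For every compact $K\subseteq X$, there is $\lambda\in\mathcal C$ with $e_\lambda<\varepsilon$ on $K$.*

This is the usual convexity argument; compare [ADR]. Suppose there is no such $\lambda$. Then the convex set
$$\{f\in C(K):f\ge e_\lambda{\restriction}K\text{ for some }\lambda\in\mathcal C\}$$
is disjoint from the open convex set $\{f:\max f<\varepsilon\}$. A functional separating them can be taken positive, because the latter set is closed downwards. After normalization it is a probability measure $\nu$ on $K$ with $\int e_\lambda\,d\nu\ge\varepsilon$ for all $\lambda\in\mathcal C$. This contradicts Step 1.

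**Step 3.** Call $A\subseteq X$ *$\alpha$-controlled* if there are assignments $(\lambda^j)$ such that
$$\{j:e_{\lambda^j}(x)<\varepsilon\}\in\mathrm{Fr}_\alpha\qquad\text{for every }x\in A.$$
Call $A$ *controlled* if it is $\alpha$-controlled for some countable $\alpha$. *We show that $X$ is controlled.*

By the definition of the filters, if $A_m$ is $\alpha_m$-controlled for all large $m$, then $\liminf_mA_m$ is $\alpha$-controlled. Applying this to constant sequences and inducting on $\beta$, we see that an $\alpha$-controlled set is $\beta$-controlled for every countable $\beta\ge\alpha$. Countably many controlled sets are therefore $\alpha$-controlled for a common $\alpha$. It follows that controlled sets are closed under countable increasing unions.

Suppose $X$ is not controlled. We can then choose $p(0),p(1),\dots$ recursively so that none of the sets
$$X_n=\{x\in X:x(i)\le p(i)\text{ for all }i<n\}$$
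is controlled. Their intersection $K$ is compact. Take $\lambda$ as in Step 2.

The open set $\{e_\lambda<\varepsilon\}$ contains some $X_n$. Otherwise, points $x_n\in X_n$ with $e_\lambda(x_n)\ge\varepsilon$ would have a subsequence converging to a point of $K$, which is impossible by continuity. But then the constant sequence $\lambda^j=\lambda$ shows that $X_n$ is controlled, a contradiction.

**Step 4.** Take finite sets $Q_m$ increasing to $\Lambda$, and let $\varepsilon_m=2^{-m}$. Apply Step 3 to each pair $(Q_m,\varepsilon_m)$. We obtain witnesses $(\lambda^{m,j})_j$, which we may take along a common filter $\mathrm{Fr}_\alpha$. The family $(\lambda^{m,j})_{m,j}$ witnesses that $E$ is $(\alpha+1)$-amenable. ∎

Thus Question 1 for hyperfiniteness is equivalent to a statement that mentions no measures: every Fréchet amenable CBER is hyperfinite. Likewise, every measure-hyperfinite CBER is 1-amenable if and only if the Fréchet hierarchy collapses to its first level.
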